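# Symmetric chain decompositions of $L(m,n)$ for every $m$ and all large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stanley conjectured in 1980 that the lattice $L(m,n)$ of partitions in an $m\times n$ box has a symmetric chain decomposition. This was known only for $\min(m,n)\le 6$. We prove it for every $m$ and all $n\ge n_0(m)$. More generally, for any labelled poset $P$ with at least five elements and all large $n$, the lattice of $P$-partitions with parts at most $n$ has a symmetric chain decomposition whenever it is rank-symmetric. This includes the Gelfand–Tsetlin lattices of a fixed shape and the lattices of plane or solid partitions in a long box.

## 1. Introduction

A *symmetric chain decomposition* (SCD) of a graded poset is a partition into saturated chains, each symmetric about the middle rank. Let
$$L(m,n)=\{x\in\mathbb Z^m: n\ge x_1\ge\dots\ge x_m\ge0\},$$
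ordered coordinatewise. Stanley [St1] used the hard Lefschetz theorem to show that $L(m,n)$ is strongly Sperner, and asked whether it has an SCD. The affirmative answer is known as Stanley's conjecture. Donnelly [Don, end of §7] raises the SCD problem for Gelfand–Tsetlin lattices and similar posets. He notes that it is open even for a single column, which is the case of $L(m,n)$.

**Previous results.** The conjecture is known for $m\le4$ (Riess [Ri], Lindström [Li], West [We]) and for $m=5,6$, by computer-assisted constructions of Wen [W1, W2]. For general $m$, O'Hara [OH] found an SCD of the denser order in which any two elements of different ranks are comparable. Dhand [Dh] found one for a subposet of generic partitions. Proctor [Pr] proved that Gelfand–Tsetlin lattices are strongly Sperner. Early [Ea] gave an SCD for plane partitions in a $2\times2\times n$ box.

**Theorem A.** *For every $m$ there is an $n_0(m)$ such that $L(m,n)$ has a symmetric chain decomposition for all $n\ge n_0(m)$.*

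For $m\ge5$ this is a case of a more general theorem. Let $P$ be a partial order on $\{1,\dots,m\}$. For each cover $i\lessdot_P j$, put $\chi_{ij}=1$ if $i>j$ as integers, and $\chi_{ij}=0$ otherwise. The $P$-partitions with parts at most $n$ form the distributive lattice
$$A_P(n)=\{x\in\{0,\dots,n\}^m:\ x_i-x_j\ge\chi_{ij}\text{ whenever }i\lessdot_Pj\}.$$

**Theorem B.** *Let $m\ge5$, and let $n$ be sufficiently large in terms of $P$.*

1. *$A_P(n)$ is rank-unimodal and Sperner.*
2. *If $A_P(n)$ is rank-symmetric, it has a symmetric chain decomposition.*
3. *In that case, for each fixed $T$, it has more than $T^n$ such decompositions once $n$ is large in terms of $P$ and $T$.*

**Corollary C.** *The following lattices have SCDs for all sufficiently large $n$.*

1. *The Gelfand–Tsetlin lattice of semistandard tableaux with entries at most $n+1$, for any fixed shape or skew shape with at least five cells.*
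2. *The lattice of order ideals of $Q\times[n]$, for any fixed self-dual poset $Q$ with at least five elements. For example, $Q$ may be a product of any number of chains, or a minuscule poset as in [Don, §9].*

Both families have the form $A_P(n)$. The first is rank-symmetric because skew Schur functions are symmetric, and the second is self-dual. Part 3 of Theorem B proves, for $m\ge5$, Dorward's conjecture [Dor] that the number of SCDs of $L(m,n)$ grows superexponentially in $n$.

We do not prove Stanley's conjecture for all pairs $(m,n)$. The proof uses compactness, and we give no explicit value of $n_0(m)$.

**Method.** Anderson and Griggs [An, Gr] build an SCD from the middle outwards when the poset has the normalized matching property. That property fails for $L(m,n)$; for instance, $(a,\dots,a)$ has only one upper cover. In §§3–5 we show that, away from the extreme ranks, it holds with room to spare except on sets of bounded size. This gives no control over the extreme ranks. To handle them, we reserve in §6 a family of long chains that can be reconnected by any even permutation. In §7 we use the spare room to stop every other chain before it reaches the extreme ranks. The idea of reserving a flexible structure comes from the absorption method [RRS].

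## 2. Preliminaries

Write $d=m-1$ and $A=A_P(n)$. The *level* of a point is its coordinate sum. Let $A_k$ be level $k$ of $A$, and put $p_k=|A_k|$. Distances are measured in the maximum norm, and constants may depend on $P$.

If $x<y$ in $A$ and $i$ is $P$-minimal subject to $x_i<y_i$, then $x+e_i\in A$. So the covers of $A$ are unit steps. For $X\subseteq A_k$, let $\nabla X$ be its set of upper covers, and define the *surplus*
$$\operatorname{sur}(X)=|\nabla X|-|X|.$$

We use three basic facts.

* **(F1)** $A$ is a disjoint union of *pieces*, one for each of the $e(P)$ linear extensions of $P$. After a permutation of coordinates and a bounded translation, each piece is $L(m,n-j)$ for some $0\le j<m$ [St2, Lemma 3.15.3].
* **(F2)** The dual $A^*=\{(n,\dots,n)-x:x\in A\}$ is again of the form $A_{P'}(n)$.
* **(F3)** For $k\le n$, the levels up to $k$ do not depend on $n$. If $a$ is minimal in $P$, then $x\mapsto x+e_a$ injects $A_{k-1}$ into $A_k$.

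We also use the Loomis–Whitney inequality [LW] in the following form: for finite $Y\subset\mathbb Z^d$, there is a coordinate direction in which at least $|Y|^{1-1/d}$ lines meet $Y$.

Let $b_m(k)$ be the size of level $k$ of the cube $\{0,\dots,n\}^m$. Let $B_m$ be the density of a sum of $m$ independent uniform variables on $[0,1]$. For $m\ge2$, Riemann sums give, uniformly in $k$,
$$b_m(k)=n^{m-1}\bigl(B_m(k/n)+o(1)\bigr).$$
Both $b_m$ and $B_m$ are log-concave, being convolutions of log-concave functions. For $m\ge2$, the function $B_m$ is strictly log-concave on $(0,m)$, since it is piecewise a nonconstant polynomial.

For $m\ge3$, the function $\theta_m=B_m'/B_m$ is therefore continuous and strictly decreasing on $(0,m)$. It satisfies $\theta_m(m-s)=-\theta_m(s)$, and $\theta_m(s)=(m-1)/s$ for $s\le1$. Since $B_m(s)=\int_0^1B_{m-1}(s-t)\,dt$, the number $\theta_m(s)$ is a weighted average of the numbers $\theta_{m-1}(s-t)$. Hence
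$$\theta_m(s)<\theta_{m-1}(s-1)\qquad(m\ge4,\ 1<s<m).\tag{1}$$

**Lemma 1.** *Let $m\ge5$. For $j=0,1,2$, the $j$-th difference of $(p_k)$ is*
$$\frac{e(P)}{m!}\,n^{d-j}\bigl(B_m^{(j)}(k/n)+o(1)\bigr),$$
*uniformly in $k$. For large $n$, the sequence $(p_k)$ is unimodal, with its maximum at $k=(m/2+o(1))n$.*

*Proof.* By (F1), it suffices to prove the formula for $L(m,n)$, which is the set of $S_m$-orbits on the cube. Apply Burnside's lemma. A cycle of length $\ell$ contributes a factor $1+q^\ell+\dots+q^{n\ell}$ to the generating function of the fixed points. Taking a difference multiplies this function by $1-q$.

The identity permutation gives the main term. A permutation with $c<m$ cycles, $f$ of them of length one, contributes $O(n^{c-1-\min(j,f)})$. This is $O(n^{d-j-1})$, because $f\ge3$ when $c=m-1$ and $f\ge1$ when $c=m-2$.

Now $B_m''(m/2)=2B_{m-2}(m/2)-2B_{m-2}(m/2-1)<0$. So $(p_k)$ is concave in some window $|k/n-m/2|\le\delta$. It is nondecreasing for $k\le n$ by (F3), and increasing for $n\le k\le(m/2-\delta/2)n$ by the case $j=1$. Duality finishes the proof. ∎

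Put $\alpha_k=(p_k-p_{k-1})/p_k$. Apply Lemma 1 with $n$ replaced by $\min(n,k)$, as (F3) allows. For large $k\le(m+1)n/2$ this gives
$$p_k=\Theta(k^d),\qquad \alpha_k=O(1/k),\qquad\text{and}\qquad \alpha_k\ge1/k\ \text{ if }k\le n.\tag{2}$$

## 3. Shadows of large sets

We begin with the normalized flow on a product of chains [Ha, HK], and record its limiting behaviour. Let
$$\Omega=\{\xi\in(0,1)^m:\xi_a+\xi_b\ne1\text{ for all }a\ne b\}.$$

**Lemma 2.** *Let $m\ge2$. The edges $x\to x+e_i$ of the cube have weights $v_i(x)\ge0$ with the following properties.*

1. *For $0\le k<mn$, each point of level $k$ emits total weight $1$, and each point of level $k+1$ receives $b_m(k)/b_m(k+1)$.*
2. *For fixed $\delta>0$ and large $n$, all $v_i$ are bounded below on $[\delta n,(1-\delta)n]^m$ by a positive constant.*
3. *There are continuous functions $\bar v_i$ on $\Omega$ such that $v_i(x)-\bar v_i(x/n)\to0$, uniformly for $x/n$ in compact subsets of $\Omega$. Moreover $\bar v_i(\xi)=\bar v_j(\xi)$ whenever $\xi_i=\xi_j$.*

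*Proof.* We construct, by induction on $m$, a random upward step that carries the uniform distribution on level $k$ to that on level $k+1$. The case $m=1$ is trivial.

Write $b=b_{m-1}$, and let $F_k$ be the distribution function of $x_1$ on level $k$. When $x_1=u$, raise $x_1$ with probability
$$\rho=\frac{F_k(u)-F_{k+1}(u)}{F_k(u)-F_k(u-1)}.$$
Otherwise apply the inductively defined step to the other coordinates. Log-concavity of $b$ gives $F_{k+1}\le F_k$, so $\rho\ge0$. With $F=F_k(u-1)$, direct calculation gives
$$1-\rho=\frac{b_m(k)}{b_m(k+1)}\cdot\frac{(1-F)\,b(k+1)+F\,b(k-n)}{b(k-u)}\ \ge0.\tag{3}$$
Also $\rho=0$ if $u=n$, and $\rho=1$ if all other coordinates equal $n$. After the step, $x_1$ has distribution function $F_{k+1}$ and the other coordinates are conditionally uniform. This proves property 1.

For $m=2$, the weights are $(x_i+1)/(k+2)$ if $k<n$, and $(n-x_i)/(2n-k)$ if $k\ge n$. These have the required lower bound and limit.

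For $m\ge3$, let $x/n\to\xi\in(0,1)^m$. Put $s=\sum\xi_i$, $B=B_{m-1}$ and $\Phi(u)=B_m(s)^{-1}\int_0^uB(s-t)\,dt$. Then (3) converges locally uniformly to
$$\frac{(1-\Phi(\xi_1))B(s)+\Phi(\xi_1)B(s-1)}{B(s-\xi_1)}.$$
This is positive, because $0<\Phi(\xi_1)<1$ and $B(s)+B(s-1)>0$. By strict log-concavity, $B(s-u)$ is a strictly concave function of $\Phi(u)\in[0,1]$, with end values $B(s)$ and $B(s-1)$. So the limit is also less than $1$.

Induction now gives property 2 and the convergence in property 3. Averaging the weights over all coordinate permutations gives the symmetry. ∎

**Lemma 3.** *Let $m\ge3$, $n\to\infty$ and $k/n\to s\in(0,m)$. If $X\subseteq A_k$ and $|X|=\Theta(n^d)$, then*
$$\liminf\ n\operatorname{sur}(X)/|X|\ \ge\ \theta_m(s).$$
*The inequality is strict if also $|A_k\setminus X|=\Theta(n^d)$.*

*Proof.* Call the hyperplanes $x_i-x_j=\chi_{ij}$, for $i\lessdot_Pj$, the *walls*. For each wall choose an index $l\notin\{i,j\}$. Give the edges from $A_k$ to $A_{k+1}$ the weights of Lemma 2, with one change. If $x$ lies on the wall for $(i,j)$, so that $x+e_j\notin A$, add $v_j(x)$ to the weight of $x\to x+e_l$, provided that edge lies in $A$.

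Only $O(n^{d-2})$ points of the two levels lie within distance $3$ of two walls, or of a wall and the boundary of the cube. Apart from these, each point of $A_k$ emits weight $1$, and each $y\in A_{k+1}$ on no wall receives
$$b_m(k)/b_m(k+1)=1-\theta_m(s)/n+o(1/n).$$
If $y$ lies on the wall for $(i,j)$, the amount it receives differs from this by $v_j(y-e_l)-v_i(y-e_i)$.

By Lemma 2(3), this difference tends uniformly to $0$ when $y/n$ stays at distance at least $\delta$ from the complement of $\Omega$. There are $O(\delta n^{d-1})$ other wall points, since each form $x_a$ or $x_a+x_b$ is linearly independent of $x_i-x_j$ and the coordinate sum. Since $\delta$ is arbitrary, the total absolute error is $o(n^{d-1})$.

Let $W$ be the total weight of the edges from $A_k\setminus X$ to $\nabla X$. Counting the weight received by $\nabla X$ gives
$$|X|+W\le(1-\theta_m(s)/n)\,|\nabla X|+o(n^{d-1}).$$
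This proves the first assertion. For the second, it suffices to show that $W/n^{d-1}$ is bounded away from $0$.

For small $\delta$, there are $\Theta(n^{2d})$ pairs $x\in X$, $x'\in A_k\setminus X$ in which both points are at distance at least $\delta n$ from the walls and from the boundary of the cube. Join each pair by a path of $O(n)$ steps $e_i-e_j$ that stays within $O(1)$ of the segment between them. Choose the shape of the path to depend only on $x'-x$. There are $O(n^d)$ shapes, so any given step is used by $O(n^{d+1})$ paths.

Each path contains a step from some $z\in X$ to $z+e_i-e_j\notin X$. The number of distinct such steps is therefore at least a positive constant times $n^{d-1}$. Each gives an edge from $z+e_i-e_j$ to $z+e_i\in\nabla X$, whose weight is bounded below by Lemma 2(2). Each edge arises at most $m$ times. ∎

## 4. Shadows of small sets

In this section we work in $L(m,n)$. Put $x_0=n$ and $g_i(x)=x_{i-1}-x_i$ for $1\le i\le m$.

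**Lemma 4.** *Fix $\delta>0$. Let $n$ be large, $k\le(m-\delta)n$ and $X\subseteq L(m,n)_k$. Then*
$$\operatorname{sur}(X)\ \ge\ \frac1n\sum_{y\in\nabla X}\ \sum_{i:\,y-e_i\notin X}g_i(y)\ -\ O(|X|/n).\tag{4}$$
*If $|X|$ is bounded, then $\operatorname{sur}(X)\ge0$ for large $n$. If in addition $\operatorname{sur}(X)=0$ and $X\ne\emptyset$, then some element of $X$ has exactly one upper cover.*

*Proof.* On levels $k$ and $k+1$, the sum $D(x)=\sum_ig_i(x)=n-x_m$ lies between $\delta n/(2m)$ and $n$. Give $x\to x+e_i$ the weight $g_i(x)/D(x)$. Each $x$ emits $1$, and each $y\in\nabla X$ receives from $X$ at most
$$\sum_{i:\,y-e_i\in X}\frac{g_i(y)+1}{D(y)}\ \le\ 1+\frac m{D(y)}-\frac1n\sum_{i:\,y-e_i\notin X}g_i(y).$$
Summing over $y$ gives (4). For bounded $X$, integrality gives $\operatorname{sur}(X)\ge0$.

Suppose equality holds. Choose $x\in X$ and $i$ with $g_i(x)$ as large as possible, so that $g_i(x)=\Theta(n)$. If $y=x+e_j$ were an upper cover with $j\ne i$, then (4) would force $y-e_i\in X$. But $g_i(y-e_i)>g_i(x)$, a contradiction. ∎

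The next lemma is a discrete form of the usual ball-growing argument.

**Lemma 5.** *Let $d\ge2$, $0<c\le1$ and $\psi(V)=\max(0,\,cV^{1-1/d}-3)$. Let $V(t_0)\le\dots\le V(t_1)$ be nonnegative integers, and let $\sigma\ge0$. Suppose that*
$$V(t_1)^{1/d}<\frac{c\,(t_1-t_0)}{12d}\qquad\text{and}\qquad\sigma V(t_1)^{1/d}\le\frac c2.$$
*Then some $t\in(t_0,t_1]$ satisfies*
$$\psi(V(t-1))-\bigl(V(t)-V(t-1)\bigr)\ \ge\ \sigma\bigl(V(t)-(12/c)^2\bigr).$$

*Proof.* Put $U(t)=cV(t)^{1-1/d}$. Some $t$ has $V(t)-V(t-1)\le U(t)/12$, since otherwise $V^{1/d}$ would increase by at least $c/(12d)$ at every step.

If $U(t)<12$, then $V(t)=V(t-1)\le(12/c)^2$, and the conclusion holds. If $U(t)\ge12$, then $V(t-1)\ge\frac{11}{12}V(t)$. The left side is then at least $\frac{10}{12}U(t)-3\ge\frac12U(t)\ge\sigma V(t)$. ∎

**Lemma 6.** *Let $m\ge3$ and $X\subseteq L(m,n)_k$. Put*
$$Y=\{x\in X:x_1\le t\},\qquad\partial_t=\{y\in\nabla X:y_1\le t,\ y-e_1\notin X\}.$$
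*Then $|\partial_t|\ge m^{-2}|Y|^{1-1/d}-1$.*

*Proof.* Call $x\in Y$ an *exit* if all its coordinates are equal, or if it has an upper cover $x+e_i$ with $i\ge2$ and $x+e_i-e_1\notin X$. There are at most $m|\partial_t|+1$ exits. Every $x\in Y$ with $x_1=x_2$ is an exit.

Put $f_j=e_2+\dots+e_j-(j-1)e_1$, with $f_1=0$. The vectors $f_2,\dots,f_m$ form a basis of the lattice of integer vectors with sum zero. By Loomis–Whitney, for some $j$ at least $|Y|^{1-1/d}$ lines in direction $f_j$ meet $Y$.

Let $x$ be the last point of $Y$ on such a line. Let $i\le j$ be least with $x+f_i\notin Y$. Then $x+f_{i-1}$ is an exit. Indeed, if $i\ge3$, its coordinate $i-1$ has just been raised, so coordinate $i$ can be raised. If $i=2$, either coordinate $2$ can be raised or $x_1=x_2$. Each exit arises from at most $m$ lines, and the bound follows. ∎

**Proposition 7.** *Let $m\ge5$ and $0<s<m$. There is a $\tau>\theta_m(s)$ with the following property. If $X\subseteq L(m,n)_k$, where $n\to\infty$, $k/n\to s$, $|X|\to\infty$ and $|X|=o(n^{m-1})$, then*
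$$\liminf\ n\operatorname{sur}(X)/|X|\ \ge\ \tau.\tag{5}$$

*Proof.* Put $s_\ell=s-(m-\ell)$. By (1) and the other properties of $\theta_m$, we can choose $\tau>\theta_m(s)$ such that

* $\tau\le\theta_\ell(s_\ell)$ whenever $3\le\ell<m$ and $s_\ell>0$;
* $\tau\le0$ if $s>m/2$;
* $\tau\le-2/(m-s)$ if $s\ge m-1$.

An *$\ell$-sequence* is a sequence of sets $X\subseteq L(\ell,n)_k$ with $n\to\infty$, $k/n\to s_\ell$ and $|X|\to\infty$. Call it *small* if $|X|=o(n^{\ell-1})$, and *good* if it satisfies (5).

Every $2$-sequence is good. Such sequences exist only if $s\ge m-2>m/2$, so $\tau\le0$. Two consecutive levels of $L(2,n)$ form a path. Hence $\operatorname{sur}(X)\ge0$ unless $k\ge n$ and $X$ is the whole level. In that case $\operatorname{sur}(X)\ge-1$ and $|X|\ge(2n-k)/2$, and the third condition on $\tau$ applies.

Now let $3\le\ell\le m$, and assume that all $(\ell-1)$-sequences are good. We show that all small $\ell$-sequences are good. For $\ell<m$, Lemma 3 and passage to subsequences then show that all $\ell$-sequences are good. For $\ell=m$ we obtain the proposition.

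We may assume $\operatorname{sur}(X)\le\tau|X|/n$ throughout the sequence. Put $X_b=\{x\in X:x_1=b\}$ and $V(t)=\sum_{b\le t}|X_b|$. Regard each fibre $X_b$ as a subset of level $k-b$ of $L(\ell-1,b)$, and compute its surplus there. Splitting $\nabla X$ according to its first coordinate gives, for every $t\le n$,
$$\operatorname{sur}(X)\ \ge\ |\partial_t|-|X_t|+\sum_{b>t}\operatorname{sur}(X_b).\tag{6}$$

Choose an integer $h=o(n)$ with $h/|X|^{1/(\ell-1)}\to\infty$. Lemma 6, and Lemma 5 with $\sigma=|\tau|/n$, give a $t\in(n-h,n]$ such that
$$|\partial_t|-|X_t|\ \ge\ \tau V(t)/n-O(1/n).\tag{7}$$

For $b>t$ we have $b/n\to1$ and $(k-b)/b\to s_{\ell-1}$ uniformly. Fix $\varepsilon>0$. By the induction hypothesis, there is a constant $H$ such that, for large $n$, every such fibre of size at least $H$ satisfies
$$\operatorname{sur}(X_b)\ge(\tau-\varepsilon)|X_b|/n.\tag{8}$$
By Lemma 4 and integrality, a smaller fibre can violate (8) only if $\tau>0$ and the fibre contains an element with exactly one upper cover in $L(\ell-1,b)$. Such an element has the form
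$$x_1=\dots=x_{i-1}=b>x_i=\dots=x_\ell\qquad(i\ge2).$$

Since $\tau>0$, we have $s\le m/2$, and so $s_\ell<\ell-1$. It follows that $i<\ell$ and $g_i(x)\ge b-k/\ell=\Theta(n)$. If $b<n$, put $y=x+e_1$. Then $y-e_i$ is not a partition, so $y$ contributes at least a positive constant to the right side of (4). Different fibres give different points $y$.

Thus only $1+O(|X|/n)$ fibres violate (8). They have surplus zero and contain $o(|X|)$ elements in total. Combining (6), (7) and (8) gives $\operatorname{sur}(X)\ge(\tau-\varepsilon-o(1))|X|/n$. Since $\varepsilon$ is arbitrary, the sequence is good. ∎

## 5. Expansion and fractional matchings

From now on $m\ge5$. Let $G_k$ be the bipartite cover graph with lower class $A_{k-1}$ and upper class $A_k$. Write $\Gamma(X)$ for the neighbourhood of $X$. Throughout this section, $k$ exceeds a large constant and $k\le(m+1)n/2$.

**Theorem 8.** *There are constants $\eta\in(0,1)$ and $C$ such that every subset $X$ of one class of $G_k$ with $|X|\le\frac23p_k$ satisfies*
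$$|\Gamma(X)|\ \ge\ (1\pm\alpha_k+\eta/k)\,|X|-C/k.\tag{E}$$
*The sign is $+$ for the lower class and $-$ for the upper class.*

*Proof.* By (F3) we may assume $n\le k$. If the theorem fails, there are counterexamples with $k\to\infty$, $\eta\to0$ and $C\to\infty$. Pass to a subsequence on which the sign is fixed and $k/n\to s\in[1,(m+1)/2]$. By Lemma 1, $n\alpha_k\to\theta_m(s)$.

Suppose the sets lie in the lower class. Their surplus is at least the sum of their surpluses within the pieces of (F1). Lemma 4 therefore rules out bounded sets, and so $|X|\to\infty$.

On a further subsequence, either $|X|=\Theta(n^d)$ or $|X|=o(n^d)$. In the first case apply the strict form of Lemma 3. In the second, apply Proposition 7 to the pieces in which $X$ is unbounded, and Lemma 4 to the others. Either way $\liminf n\operatorname{sur}(X)/|X|>\theta_m(s)$, which contradicts the choice of the counterexamples.

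For the upper class, argue in $A^*$ and use $\theta_m(m-s)=-\theta_m(s)$. ∎

Call a matching in $G_k$ *sparse* if, apart from at most three of its edges, all edges have the same direction and their lower ends are congruent modulo $2\mathbb Z^m$.

**Lemma 9.** *Fix $\gamma>0$, let $\varepsilon>0$ be sufficiently small, and let $k$ be large. Suppose that $A$ contains every lattice point within distance $\gamma k$ of a point $z\in A_k$. Let $M$ be a sparse matching whose vertices lie within distance $\varepsilon k$ of $z$. Then the graph $G'$ obtained by deleting these vertices from $G_k$ satisfies (E), with $\eta/2$ in place of $\eta$ and a larger constant $C$.*

*Proof.* Write $\Gamma'$ for neighbourhoods after the deletion.

*A local estimate.* We first work in the two full levels of $\mathbb Z^m$. We claim that every finite set $X$ of undeleted points in one level satisfies
$$|\Gamma'(X)|\ge|X|+\psi(|X|),\tag{9}$$
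where $\psi$ is as in Lemma 5 with $c=2^{-d-1}$. By symmetry we may assume that $X$ lies in the lower level. We may also assume $X\neq\emptyset$.

Identify both levels with $\mathbb Z^d$ by forgetting the coordinate in the common direction of $M$. After a translation, the nonexceptional edges of $M$ occupy the same set $O\subset2\mathbb Z^d$ on both levels. Put
$$\partial=\{y\notin X\cup O:\ y-e_j\in X\text{ for some }j\}.$$
Then $|\Gamma'(X)|\ge|X|+|\partial|-3$. We bound $|\partial|$ in two ways.

If some $x\in X$ has an odd coordinate, the $d-1$ positive rays from $x$ in the other directions avoid $O$, and each meets $\partial$. If no point of $X$ has an odd coordinate, all $d$ points $x+e_j$ lie in $\partial$. Hence $|\partial|\ge d-1\ge3$.

Next, let $X'$ consist of the points of $X$ with all coordinates odd. Coordinate lines through $X'$ avoid $O$, so Loomis–Whitney gives $|\partial|\ge|X'|^{1-1/d}$. Starting at any $x\in X$, raise its even coordinates one at a time. This path avoids $O$, and it either meets $\partial$ or ends in $X'$. Thus $|X|\le2^d(|\partial|+|X'|)$, and so $|\partial|\ge c|X|^{1-1/d}$. This proves (9).

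*Combining the estimates.* Now let $X$ lie in one class of $G'$, with $|X|\le\frac23p_k$. Put $\lambda=1\pm\alpha_k+\eta/k$, and choose a constant $C_1>0$ such that $\sigma=C_1/k\ge\lambda-1$. Let $V(t)$ be the number of points of $X$ within distance $t$ of $z$. Fix $\delta=\min(\gamma/2,\,c/(6C_1))$, assume $\varepsilon<\delta/4$, and put $t_0=\lceil\varepsilon k\rceil$ and $t_1=\lfloor\delta k\rfloor$.

For $t_0<t\le t_1$, apply (9) to the points of $X$ at distance less than $t$ from $z$, and (E) to those at distance greater than $t$. The two neighbourhoods are disjoint, and the second avoids $M$. Therefore
$$|\Gamma'(X)|\ge\lambda|X|-C/k+\Bigl[\psi(V(t-1))-\bigl(V(t)-V(t-1)\bigr)-\sigma V(t)\Bigr].$$

Since $V(t_1)\le(3\delta k)^d$, the second hypothesis of Lemma 5 holds. If the first also holds, the bracket is at least $-O(1/k)$ for some $t$, and we are done. Otherwise $|X|\ge c'k^d$, where $c'>0$ does not depend on $\varepsilon$. At $t=t_0+1$ the bracket is at least $-O((\varepsilon k)^{d-1})$. For small $\varepsilon$, this is at least $-\eta|X|/(2k)$. ∎

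Adjust $\eta$ and $C$ so that (E) holds both for $G_k$ and for the graphs $G'$. Let $G$ be any of these graphs, and suppose $\alpha_k\ge0$. Call a set $X$ in the lower class *tight* if $|\Gamma(X)|=|X|\le C/\eta$. Call a vertex *frozen* if it is a neighbour of a tight set.

A function $w\ge0$ on the upper class is *admissible* if

* its sum is $p_k-p_{k-1}$;
* it vanishes on a set of at most $2C/\eta$ vertices that includes all frozen vertices;
* it satisfies $|w-\alpha_k|\le\eta/(2k)$ outside that set.

**Lemma 10.** *For large $k$, at most $C/\eta$ vertices are frozen. For every admissible $w$, the graph $G$ has nonnegative edge weights with sum $1$ at each lower vertex and sum $1-w(y)$ at each upper vertex $y$.*

*Proof.* By (E) and integrality, every set $X$ of bounded size in either class has $|\Gamma(X)|\ge|X|$. By submodularity, the union of two tight sets therefore has surplus zero. Then (E) forces its size to be at most $C/\eta$. So the union of all tight sets is tight, which proves the first assertion.

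Write $\mu(Z)=\sum_{y\in Z}(1-w(y))$. Its total is the size of the lower class. By the weighted form of Hall's theorem, it suffices to show that $\mu(\Gamma(X))\ge|X|$ for every lower set $X$.

First suppose $|X|\le\frac23p_k$. By (E) and (2),
$$\mu(\Gamma(X))\ge\bigl(1+\eta/(3k)\bigr)|X|-C/k.$$
This suffices if $|X|\ge3C/\eta$. A smaller set is either tight, in which case $w$ vanishes on $\Gamma(X)$, or has surplus at least $1$, while $w$ has sum $O(1/k)$ on $\Gamma(X)$. The inequality holds in both cases.

Now suppose $|X|>\frac23p_k$, and let $Z$ be the complement of $\Gamma(X)$ in the upper class. Applying (E) to a subset of $X$ gives $|Z|\le p_k/2$. Since $\Gamma(Z)$ avoids $X$, it suffices to show that $\mu(Z)\le|\Gamma(Z)|$. We have
$$\mu(Z)\le\bigl(1-\alpha_k+\eta/(2k)\bigr)|Z|+O(1/k).$$
So (E) suffices once $|Z|$ exceeds a constant. For bounded $Z$, we have $\mu(Z)\le|Z|\le|\Gamma(Z)|$. ∎

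**Proof of Theorem B(1).** Unimodality is in Lemma 1. For large $k$ up to the largest level, take $w$ constant on the unfrozen vertices. Lemma 10 and Hall's theorem give a matching of $A_{k-1}$ into $A_k$. For bounded $k$ use (F3), and above the largest level argue dually. These matchings partition $A$ into chains that all meet the largest level, so $A$ is Sperner. ∎

## 6. Chains that can be reconnected

Assume from now on that $A$ is rank-symmetric, say $p_k=p_{N-k}$. By (F1), $N=mn+O(1)$. The graph between levels $N-k+1$ and $N-k$ is a graph $G_{k+O(1)}$ of $A^*$. After adjusting the constants, §5 applies to it with the same parameters $k$, $p_k$ and $\alpha_k$.

Assign the numbers $\frac m{m+1},\dots,\frac1{m+1}$ to the elements of $P$ along a linear extension, and call the resulting vector $\xi$. Round the polygonal path $0\to n\xi\to(n,\dots,n)$ to a monotone lattice path $(z_k)$ within distance $O(1)$, where $z_k$ has level $k$. There are constants $\gamma,D>0$ such that:

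* each coordinate direction is used in any $D$ consecutive steps;
* when $\min(k,N-k)$ is large, $A$ contains all lattice points within distance $\gamma\min(k,N-k)$ of $z_k$.

Fix a small $\varepsilon>0$, as in Lemma 9.

**Lemma 11.** *Let $K$ be large, and let $n$ be large in terms of $K$. There are $R$ disjoint saturated chains from level $K$ to level $N-K$, where*
$$(\varepsilon K/4m)^d\le R\le(\varepsilon K)^d,$$
*with the following properties.*

1. *Between any two consecutive levels, their edges form a matching to which Lemma 9 applies (in $A^*$ for the upper half).*
2. *For every even permutation $\pi$ of the chains, their union can be repartitioned into saturated chains joining the bottom of each chain $a$ to the top of chain $\pi(a)$.*

*Proof.* View each chain as the track of a token. Record a token at $x\in A_k$ by the first $d$ coordinates of $x-z_k$. Give the tokens the distinct *homes*
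$$\{0,2,\dots,2h\}^d,\qquad h=\lfloor\varepsilon K/4m\rfloor.$$

A token stays in place by taking the same step as $(z_k)$. It can move by $+e_j$ in $\mathbb Z^d$ when $(z_k)$ steps in direction $e_m$. It can move by $-e_j$ when $(z_k)$ steps in direction $e_j$. By waiting for suitable steps, a token can therefore follow any unoccupied path in the grid $\mathbb Z^d$.

The graph $\mathbb Z^d\setminus2\mathbb Z^d$ stays connected after any two vertices are deleted. Indeed, it is the union of the hyperplanes on which one coordinate has a fixed odd value. Each is a grid of dimension at least $3$, and any two nonparallel ones have infinite intersection. Also, every home has $2d$ neighbours in this graph. So we can move any three tokens, one at a time, to prescribed points of this graph and back, while all others stay at home.

A *switch* on three tokens is built as follows. Put $y=(-5,\dots,-5)$, and bring the tokens to $y+e_1$, $y+e_2$, $y+e_3$. When $(z_k)$ next steps in direction $e_m$, move them simultaneously to
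$$y+e_1+e_2,\qquad y+e_2+e_3,\qquad y+e_3+e_1.$$
Then return them home. The six points of the simultaneous move form a hexagon in the cover graph. Using its other perfect matching permutes the three tracks cyclically and leaves their union unchanged.

Starting at level $n$, perform two successive switches on each triple of tokens, and repeat this whole list $R$ times. At all other levels, keep the tokens at home. Every even permutation is a product of at most $R$ three-cycles, so property 2 holds.

The duration and extent of these moves are bounded in terms of $K$. So for large $n$ the tokens stay as close to $(z_k)$ as Lemma 9 requires. At each step, all but at most three tokens stay at home, so the matchings are sparse. This gives property 1. ∎

Call these chains *reserved*.

## 7. The decomposition

**Proof of Theorem B(2).** We choose, in order, $\varepsilon$ small, $K_0$ large, $K$ large and $n$ large. In particular, the estimates of §5 hold for $k\ge K_0$, and $n$ is much larger than $K$.

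At *stage $k$*, the levels $k,\dots,N-k$ have been partitioned into symmetric chains. The $p_k$ chains that reach levels $k$ and $N-k$ are *live*. To pass to stage $k-1$, we must extend $p_{k-1}$ live chains at both ends and *stop* the rest. Call a live chain *frozen* if either of its ends is frozen in the relevant graph. By Lemma 10, at most $2C/\eta$ chains are frozen.

*The extension step.* Suppose that a function $w$ on the live chains is admissible at both ends. Form a network with three layers: level $k-1$, the live chains, and level $N-k+1$. Join each chain to the elements that can extend it, and give every vertex capacity $1$.

Lemma 10, applied at both ends, gives a flow that saturates the two outer layers and sends $1-w(a)$ through each chain $a$. The polytope of saturating flows has integral vertices, so this flow is a convex combination of integral ones. Thus:

> There is a random passage to stage $k-1$ in which each live chain $a$ stops with probability $w(a)$.

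For $k>K$, the same holds with the reserved chains removed from the network, by Lemma 11(1).

*Step 1: from the middle to stage $K$.* If $N$ is even, begin with the singletons of the middle level. If $N$ is odd, begin with a perfect matching of the two middle levels that contains the reserved edges. One exists by Lemma 10 with $w=0$.

At each stage $k>K$, continue the reserved chains as prescribed. On the other live chains, take $w$ to be zero on the frozen ones and constant on the rest. This constant is
$$\frac{\alpha_kp_k}{p_k-R-O(1)}=\alpha_k+O(\varepsilon^d/k).$$
So $w$ is admissible when $\varepsilon$ is small, and we reach stage $K$.

From now on we use the full graphs. Call a chain *marked* if it contains a reserved chain. Let $u_k$ be the number of unmarked live chains at stage $k$. Since $p_K\le(2K)^d$,
$$u_K\le(1-\zeta)p_K,\qquad\text{where }\zeta=(\varepsilon/8m)^d.$$
It is important that $\zeta$ does not depend on $K$.

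*Step 2: reducing the number of unmarked chains.* Put $\beta=\zeta\eta/4$. Suppose that $K_0\le k\le K$ and $k/4<u_k\le(1-\zeta)p_k$. Set $w=0$ on the frozen chains and $w=\alpha_k+\beta/k$ on the other unmarked chains. On the remaining marked chains, let $w$ be the constant that makes the total $p_k-p_{k-1}$.

For large $K_0$, this constant differs from $\alpha_k$ by at most $2\beta/(\zeta k)=\eta/(2k)$. It is nonnegative by (2). Hence $w$ is admissible, and some outcome of the extension step has
$$u_{k-1}\le u_k-(u_k-2C/\eta)(\alpha_k+\beta/k)\le u_k\Bigl(1-\alpha_k-\frac\beta{2k}\Bigr).$$
Since $p_{k-1}=(1-\alpha_k)p_k$, it follows that
$$\frac{u_{k-1}}{p_{k-1}}\le\frac{u_k}{p_k}\Bigl(1-\frac\beta{2k}\Bigr).$$
In particular, the bound $u_k\le(1-\zeta)p_k$ persists. Choose $K$ so large that
$$p_{2K_0}\prod_{k=2K_0+1}^K\Bigl(1-\frac\beta{2k}\Bigr)<1.$$
Then we reach a stage $k_1\ge2K_0$ with $u_{k_1}\le k_1/4$.

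*Step 3: stopping the remaining unmarked chains.* We first show that, for $k\le n$, the graph $G_k$ can have frozen vertices for only one residue of $k$ modulo $m$.

Fix a minimal element $a$ of $P$, and let $X\subseteq A_{k-1}$ be nonempty and tight. By (F3), $\nabla X=X+e_a$. An element $x\in X$ with least $x_a$ therefore has no upper cover other than $x+e_a$. So every $j\ne a$ is nonminimal in $P$, and
$$x_j=\min_{i\lessdot_Pj}(x_i-\chi_{ij}).$$
These equations determine all the differences $x_j-x_a$. Hence they determine $k$ modulo $m$.

The same holds at the top. So at least $m-2$ of any $m$ consecutive stages have no frozen chains.

Perform the next $\lfloor k_1/2\rfloor$ extension steps with $w$ constant on the unfrozen chains. At a stage with no frozen chains, $w=\alpha_k>0$ everywhere, so we can stop an unmarked chain if one remains. Since $m\ge5$, there are at least $\frac3{10}k_1-O(1)\ge k_1/4$ such stages. We reach a stage $k_2\ge K_0$ at which every live chain is marked.

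*Step 4: finishing.* Use the injections of (F3) to extend the live chains downwards so that they cover all lower levels. Independently, extend them upwards to cover all higher levels. This partitions $A$ into saturated chains. Only the chains live at stage $k_2$ can fail to be symmetric.

For each $j\le k_2$, exactly $p_j-p_{j-1}$ of these chains begin at level $j$. By rank symmetry, the same number end at level $N-j$. So there is a permutation $\pi$ of these chains such that the bottom of $a$ and the top of $\pi(a)$ always have levels summing to $N$.

By (2), $p_{k_2}-p_{k_2-1}\ge2$. Two of the chains therefore begin at the same level, and we may take $\pi$ to be even. All the chains involved are marked. Extend $\pi$ by the identity to the other marked chains, and reconnect the reserved segments by Lemma 11(2). Every chain is now symmetric. ∎

**Proof of Theorem B(3).** In Lemma 11, divide the levels between $3n/2$ and $2n$ into at least $n/(5D)$ windows of length $2D$. In each window, choose any one token and let it move from home by $e_1$ and return. The conclusions of the lemma still hold.

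Each set of choices extends to an SCD, and this SCD determines the choices, since it contains the tracks through these windows. There are therefore at least $R^{n/(5D)}$ SCDs. The constant $D$ depends only on $P$, while $R$ can be made arbitrarily large by increasing $K$. ∎

Theorem A follows by taking $P$ to be a naturally labelled chain when $m\ge5$, and from [Ri, Li, We] when $m\le4$.
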